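\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notn}[thm]{Notation}

\def\G{\mathrm G}
\def\H{\mathrm H}
\def\gF{\mathfrak g}
\def\hF{\mathfrak h}
\def\tF{\mathfrak t}
\def\qF{\mathfrak q}
\def\uF{\mathfrak u}
\def\zF{\mathfrak z}
\def\mO{\mathfrak O}
\def\mcT{\mathcal T}
\def\mcM{\mathcal M}
\def\mcV{\mathcal V}
\def\mcQ{\mathcal Q}
\def\mcO{\mathcal O}
\def\mcF{\mathcal F}
\def\one{\mathbf 1}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Formal degrees and singular orbital integrals]{Formal degrees and singular orbital integrals of the discrete series of a $p$-adic group}
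\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a semisimple group over a $p$-adic field $F$ of characteristic zero, with $p$ arbitrary. In \cite{KST20}, J.-L.~Kim, S.~W.~Shin and N.~Templier showed, for $p \gg 0$, that the normalized orbital integrals of a tame supercuspidal coefficient at non-central semisimple elements are smaller than the formal degree by a power. For almost simple $\G$, we prove such a bound for the pseudo-coefficients of all discrete series representations, and for every $p$. To do so, we attach to each discrete series representation $\pi$ a semisimple element $\Gamma_\pi$ of the Lie algebra, and show that the formal degree of $\pi$ agrees, up to a bounded factor, with the Weyl product $\prod_{\alpha > 0} \max(1, |\alpha(\Gamma_\pi)|)$. We deduce the order of growth of the discrete series, and a limit multiplicity formula with an arbitrary supercuspidal component at an arbitrary finite place.
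\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a finite extension of $\mathbb Q_p$, $\G$ is a connected semisimple $F$-group, and $G = \G(F)$. In general, upright letters stand for algebraic groups, italic letters for their groups of $F$-points, and Fraktur letters for the Lie algebras of the latter. Let $\Pi_2(G)$ be the set of isomorphism classes of irreducible square-integrable representations of $G$. For $\pi \in \Pi_2(G)$, write $\Theta_\pi$ for its character, $\deg(\pi)$ for its formal degree and $f_\pi$ for a pseudo-coefficient. Normalizations are fixed in Section \ref{sec: prelim}.

Recall that the orbital integrals $O_\gamma(f_\pi)$, for $\gamma \in G$ semisimple, are the quantities through which $\pi$ enters the elliptic terms of the trace formula. One obtains $\deg(\pi)$ when $\gamma = 1$, and $\overline{\Theta_\pi(\gamma)}$ when $\gamma$ is regular elliptic. The singular elliptic elements lie between these two cases, and they cannot be avoided when one counts automorphic forms.

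In \cite{KST20}, J.-L.~Kim, S.~W.~Shin and N.~Templier study these integrals as $\pi$ varies. Let $D$ be the Weyl discriminant. For $p \gg 0$, and for the supercuspidal representations constructed by J.-K.~Yu \cite{Yu01}, they bound $|D(\gamma)|^{1/2}|O_\gamma(f_\pi)|$ at non-central $\gamma$ by a power of $\deg(\pi)$ with exponent less than $1$. From this they deduce equidistribution theorems for automorphic families. Their proof uses the explicit shape of Yu's inducing subgroups. Conjectures that go beyond Yu's representations appear in \cite[Conjecture 4.1]{KST16} and \cite[Conjecture 3.15]{KST20}. For \emph{regular} $\gamma$, A.~Szumowicz \cite{Szu23} has bounded $\Theta_\pi(\gamma)$ uniformly over compactly induced supercuspidal representations. At singular elements of a general group, we know of no power saving beyond that of \cite{KST20}.

For a compact Lie group, Weyl's formulas settle the analogous question. The dimension is a product over all roots, and the character value at $\gamma$ is bounded by products over the roots of the centralizer of $\gamma$. One may therefore ask whether every $\pi \in \Pi_2(G)$ has something like a highest weight, for which these two statements hold up to constants. We show that it does.

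Let $\tF$ be a Cartan subalgebra of $\gF$, with absolute root system $\Phi$. For $Y \in \tF$, put
\[
w_\alpha(Y) = \max(1, |\alpha(Y)|)^{1/2}, \qquad \Delta(Y) = \prod_{\alpha \in \Phi} w_\alpha(Y).
\]
For small $\eps > 0$, let $L_Y(\eps) \subset \gF$ consist of the elements whose $\tF$-component has size at most $\eps$, and whose $\alpha$-component has size at most $\eps/w_\alpha(Y)$ for each $\alpha$. Then $Y$ defines a character $\chi_Y$ of the group $\exp L_Y(\eps)$; see Subsection \ref{subsec: types}. We say that $\pi$ \emph{contains $(Y, \eps)$} if it contains this character.

For semisimple $\gamma \in G$, let $\Phi_\gamma \subset \Phi$ be the root system of its connected centralizer, taken with respect to a maximal torus containing $\gamma$. Put
\[
\eta(\gamma) = \max_\Psi \frac{|\Phi_\gamma \smallsetminus \Psi|}{|\Phi \smallsetminus \Psi|},
\]
where $\Psi$ runs over the intersections of $\Phi$ with proper subspaces of its span. We have $\eta(\gamma) < 1$ as soon as $\gamma$ is non-central in every absolutely simple factor (Lemma \ref{lm: exponent}).

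Our main result is the following.

\begin{thm} \label{thm: main}
Let $p$ be arbitrary. The constants below do not depend on $\pi \in \Pi_2(G)$.
\begin{enumerate}[label=(\roman*)]
\item\label{thm: degree} There are $\eps, C > 0$ and a finite set $\mcT$ of Cartan subalgebras such that every $\pi$ contains $(\Gamma_\pi, \eps)$ for some $\Gamma_\pi$ in a member of $\mcT$. For any such $\Gamma_\pi$,
\[ C^{-1}\Delta(\Gamma_\pi) \le \deg(\pi) \le C\Delta(\Gamma_\pi). \]
\item\label{thm: fixed} For every semisimple $\gamma \in G$, there is $C_\gamma$ such that
\[ |O_\gamma(f_\pi)| \le C_\gamma \deg(\pi)^{\eta(\gamma)}. \]
\item\label{thm: uniform} Suppose that $\G$ is almost simple over $F$, of dimension $d$. There is $C$ such that, for all non-central semisimple $\gamma \in G$,
\[ |D(\gamma)|^{1/2}\,|O_\gamma(f_\pi)| \le C \deg(\pi)^{1 - 1/(2d^2)}. \]
\end{enumerate}
\end{thm}

Some simplicity assumption is needed in \ref{thm: uniform}, as one sees by taking $\gamma = (\gamma_1, 1)$ in a product. For regular $\gamma$ we have $\eta(\gamma) = 0$, in keeping with \cite{Szu23}; our concern is with the singular elements. For Yu's representations, \ref{thm: degree} is consistent with D.~Schwein's exact formula \cite{Sch21}. In general, it suggests that $2\log_q \Delta(\Gamma_\pi)$ stands in for the adjoint conductor in the conjecture of \cite{HII08}. We make no claim about Langlands parameters.

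We give two applications.

\begin{cor} \label{cor: count}
Suppose that $\G$ is absolutely almost simple, with Coxeter number $h$. For large $x$, the number of $\pi \in \Pi_2(G)$ with $\deg(\pi) \le x$ lies between two positive constant multiples of $x^{2/h}$.
\end{cor}

The exponent $2/h$ was found by M.~Larsen and A.~Lubotzky \cite{LL08} as an abscissa of convergence, for complex simple groups and for the compact groups $\mathrm{SL}_1(D)$.

\begin{cor} \label{cor: global}
Let $\mathcal G$ be an absolutely simple adjoint group over a totally real field $k$, such that $\mathcal G(k \otimes \mathbb R)$ has a compact maximal torus. Fix any finite place $u$, an irreducible algebraic representation $\xi$ of $\mathcal G(k \otimes \mathbb R)$, and $\phi \in C_c^\infty(\mathcal G(\mathbb A^{\infty, u}))$. As $\sigma$ runs over all irreducible supercuspidal representations of $\mathcal G(k_u)$,
\[
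\sum_{\Pi_u \cong \sigma} m(\Pi)\,\mathrm{ep}(\Pi_\infty \otimes \xi)\tr \Pi^{\infty, u}(\phi)
= c\dim(\xi)\phi(1)\deg(\sigma) + O_{\xi, \phi}(\deg(\sigma)^\eta).
\]
Here $m(\Pi)$ is the multiplicity in the discrete spectrum, $\mathrm{ep}$ is the Euler characteristic of relative Lie algebra cohomology, $c \ne 0$ depends only on $\mathcal G$ and the measures, and $\eta < 1$ is the maximum of $\eta(\gamma)$ over semisimple $\gamma \ne 1$ in $\mathcal G(k_u)$.
\end{cor}

This removes the hypothesis on the residue characteristic from the limit multiplicity formula of \cite{KST20}, for fixed $\xi$ and $\phi$. That paper also tracks the dependence on $\xi$ and $\phi$, which we do not.

The strategy comes from the work of Y.~Kim, L.~Spice and S.~Varma \cite{KSV20} on Bernstein projectors. To understand an invariant distribution near a semisimple element $\gamma$, they descend it to the centralizer of $\gamma$. They place the result in a finite-dimensional space governed by a class of dual blobs, and identify it by testing against $K$-types that are compatible with descent. We do the same with $f_\pi$.

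Two things have to change. First, the good $K$-types and asymptotic expansions of \cite{Kim04, KM03, Spi18}, on which \cite{KSV20} rests, are not available for small $p$. Second, we need the finite-dimensional spaces to be controlled uniformly as $\pi$ varies. Proposition \ref{prop: cells} deals with both points. It replaces the partition of $\gF$ in \cite{Kim04} by a partition into cells of bounded size, at the price of bounded losses everywhere. Its starting point is the contraction argument behind Howe's finiteness theorem \cite{How74, HC99}. The groups $\exp L_Y(\eps)$ are coarse versions of those of \cite{Yu01}, and their eigenvectors are $p$-adic analogues of the microlocalized vectors of \cite{NV21}. The lower bound in \ref{thm: degree} comes from a divisibility argument. In \ref{thm: uniform}, as in \cite{KST20}, the saving near the center comes from the thinness of a support.

Our constants are not explicit, and we do not expect the exponent in \ref{thm: uniform} to be optimal. It would be interesting to know whether \ref{thm: uniform} holds with the exponent $\eta(\gamma)$.

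\section{Some notation and preliminaries} \label{sec: prelim}

Let $\mO$ be the ring of integers of $F$, $\varpi$ a uniformizer and $q$ the size of the residue field. The absolute value on $\bar F$ satisfies $|\varpi| = q^{-1}$. Put $d = \dim \gF$. The eigenvalues of $X \in \gF$ are those of $\ad X$ on $\gF$.

The constants implied by $\ll$ and $\asymp$ may depend on $G$ and on auxiliary data that have been fixed, such as a subgroup, a Cartan subalgebra, $\gamma$ or $\eps$. They never depend on $\pi$, on the variable $Y$, or on a test function.

\subsection{Orbital integrals and the Fourier transform}

Fix a character $\psi$ of $F$ that is trivial on $\mO$ but not on $\varpi^{-1}\mO$. Let $\H \subset \G$ be a \emph{full-rank subgroup}, meaning a connected reductive subgroup that contains a maximal torus. The Killing form $\langle\ ,\ \rangle$ of $\gF$ is non-degenerate on $\hF$. We put $\hat f(Z) = \int_\hF f(X)\psi(\langle X, Z\rangle)\,dX$, using the self-dual measure, and write $L^\perp \subset \hF$ for the dual of a lattice $L \subset \hF$. An $H$-domain is an open, closed, $H$-invariant subset of $\hF$.

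Connected centralizers of semisimple elements fall into finitely many conjugacy classes. We fix Haar measures on them, compatibly with conjugation, and give compact maximal tori mass $1$. For semisimple $X \in \hF$ with centralizer $H_X$, put
\[
O_X(f) = \int_{H/H_X} f(\Ad(h)X)\,dh, \qquad I_X(f) = |D^H(X)|^{1/2}O_X(f),
\]
where $D^H(X) = \det(\ad X \mid \hF/\hF_X)$. On the group we define $O_\gamma$ using the connected centralizer, and put $D(\gamma) = \det(1 - \Ad\gamma \mid \gF/\gF_\gamma)$. For $f, f' \in C_c^\infty(\hF)$, put
\[
(f, f') = \sum_{\tF} |W(H, T)|^{-1} \int_\tF I_X(f)\overline{I_X(f')}\,dX, \qquad \|f\| = (f, f)^{1/2}.
\]
The sum is over the conjugacy classes of Cartan subalgebras, and $dX$ is the measure in Weyl's integration formula. Write $f \sim f'$ if $\|f - f'\| = 0$, that is, if $f$ and $f'$ have the same regular semisimple orbital integrals. Call $f$ \emph{cuspidal} if its orbital integrals vanish at all non-elliptic regular semisimple elements.

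\begin{remark} \label{rmk: review}
We use the following known results.
\begin{enumerate}[label=(\alph*)]
\item\label{density} If $f \sim 0$, then all invariant distributions vanish on $f$ \cite[Theorem 3.1]{HC99}. Hence the Fourier transform preserves $\sim$. Moreover, if the regular semisimple orbital integrals of $f$ vanish on an $H$-domain, then so do all its semisimple orbital integrals.
\item\label{Kottwitz} For fixed $f$, the function $X \mapsto I_X(f)$ is bounded on the set of \emph{all} semisimple elements. This is due to R.~Kottwitz \cite[Appendix A]{ST16}.
\item\label{isometry} Suppose that $H$ has compact center. If $f$ is cuspidal, then so is $\hat f$, and $\|\hat f\| = \|f\|$. This is the cuspidal case of J.-L.~Waldspurger's local trace formula \cite{Wal95}.
\item\label{domain} The union ${}^HL$ of the conjugates of a lattice $L$ contains an $H$-domain containing $0$ \cite[Section 2]{HC99}.
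\end{enumerate}
\end{remark}

\begin{remark} \label{rmk: Hensel}
We also use Hensel's lemma in the following form. Let $\lambda \colon \mcM \to \mcM'$ be an isomorphism of $\mO$-lattices. Let $E \colon \mcM \to \varpi\mcM'$ be a map such that $E(x) - E(x') \in \varpi t\mcM'$ whenever $t \in \mO$ and $x - x' \in t\mcM$. Then $\lambda + E$ is a bijection from $\mcM$ to $\mcM'$ that carries Haar measure to Haar measure.
\end{remark}

\subsection{Pseudo-coefficients and their descents} \label{subsec: pseudo}

The orbital integrals of a pseudo-coefficient do not depend on its choice \cite{Kaz86}. We take $f_\pi$ to be the Euler--Poincar\'e function of P.~Schneider and U.~Stuhler, and recall its properties from \cite[Section III.4]{SS97}.

Let $\mcF$ run over representatives for the finitely many $G$-orbits of facets in the building, and let $G_\mcF$ be the stabilizer of $\mcF$. The function $f_\pi$ is supported on $\bigcup G_\mcF$. There are finite-dimensional $G_\mcF$-stable subspaces $\pi_\mcF \subset \pi$ such that
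\begin{equation} \label{eqn: EP}
\deg(\pi) = f_\pi(1) = \sum_\mcF (-1)^{\dim \mcF}\frac{\dim \pi_\mcF}{\vol(G_\mcF)}.
\end{equation}
For regular semisimple $\gamma$, the integral $O_\gamma(f_\pi)$ equals $\overline{\Theta_\pi(\gamma)}$ if $\gamma$ is elliptic, and is zero otherwise. The orthogonality relations give
\begin{equation} \label{eqn: orthogonality}
\int_T |D(t)|\,|\Theta_\pi(t)|^2\,dt \ll 1
\end{equation}
for every compact maximal torus $T$. If $\pi$ is supercuspidal, then $f_\pi$ has trace $1$ on $\pi$ and trace $0$ on every other irreducible representation.

Now let $\gamma \in G$ be semisimple, with connected centralizer $\H$. Harish-Chandra's semisimple descent \cite{HC99} provides an $H$-domain $U \ni 0$, independent of $\pi$, with the following properties. The function $\theta_\pi(X) = \one_U(X)\Theta_\pi(\gamma e^X)$ is locally integrable. For semisimple $X \in U$, the connected centralizer of $\gamma e^X$ is $H_X$, and $|D(\gamma e^X)| = |D(\gamma)||D^H(X)|$. Finally, there is $f_\pi^\gamma \in C_c^\infty(U)$ such that
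\[ O_X(f_\pi^\gamma) = O_{\gamma e^X}(f_\pi) \quad \text{for all semisimple $X \in U$.} \]

If the center of $H$ is not compact, then $f_\pi^\gamma \sim 0$, so $O_\gamma(f_\pi) = 0$. Otherwise $\gamma$ is called elliptic, and it lies in a compact maximal torus. In that case $f_\pi^\gamma$ is cuspidal, and Weyl's integration formula and \eqref{eqn: orthogonality} give
\begin{equation} \label{eqn: pairing}
\theta_\pi(f) = (f, f_\pi^\gamma) \ \text{ for cuspidal $f$}, \qquad \|f_\pi^\gamma\| \ll 1.
\end{equation}

\subsection{Lattices and $K$-types attached to a semisimple element} \label{subsec: types}

For each Cartan subalgebra $\tF$ of $\gF$, fix a basis of $\gF \otimes \bar F$ consisting of $\tF$-eigenvectors. Identify $X \in \gF$ with the matrix $(x_{ij})$ of $\ad X$ in this basis. Thus $Y \in \tF$ is a diagonal matrix, with entries $y_i$.

\begin{notn}
Put $w_{ij} = \max(1, |y_i - y_j|)^{1/2}$, and
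\[
|X| = \max |x_{ij}|, \qquad |X|_Y = \max w_{ij}|x_{ij}|, \qquad |X|_Y^* = \max w_{ij}^{-1}|x_{ij}|.
\]
For a subspace $\mathfrak a \subset \gF$, put
\[
L_Y^{\mathfrak a}(\eps) = \{X \in \mathfrak a : |X|_Y \le \eps\}, \qquad
B_Y^{\mathfrak a}(R) = \{X \in \mathfrak a : |X|_Y^* \le R\}.
\]
We omit the superscript when $\mathfrak a = \gF$. If $\hF \supset \tF$ has root system $\Phi_H$, put $\Delta_H(Y) = \prod_{\alpha \in \Phi_H} w_\alpha(Y)$.
\end{notn}

We have $w_{ik} \le w_{ij}w_{jk}$, and $\langle Y, [X, X']\rangle = \sum (y_i - y_j)x_{ij}x'_{ji}$. Therefore
\begin{equation} \label{eqn: norms}
\begin{gathered}
|[X, X']|_Y \le |X|_Y|X'|_Y, \qquad |\langle Y, [X, X']\rangle| \le |X|_Y|X'|_Y, \\
|\langle X, X'\rangle| \le |X|_Y|X'|_Y^*.
\end{gathered}
\end{equation}

If $X = X_0 + \sum X_\alpha$ is the root decomposition, then $|X|_Y$ is the maximum of $|X_0|$ and the numbers $w_\alpha(Y)|X_\alpha|$, and similarly for $|X|_Y^*$. In particular, the restrictions of these norms to $\hF$ do not change when $Y$ is translated by the center of $\hF$.

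The function $\alpha \mapsto w_\alpha(Y)$ is even and Galois invariant. So $\hF$ is an orthogonal direct sum of $F$-subspaces, on each of which $|\cdot|_Y$ and $|\cdot|_Y^*$ are reciprocal multiples of $|\cdot|$. Only finitely many such decompositions occur as $Y$ varies. Hence there is $c$, independent of $Y$, $\eps$ and $R$, such that
\begin{equation} \label{eqn: duals}
L_Y^\hF(\eps)^\perp \subset B_Y^\hF(c/\eps), \qquad B_Y^\hF(R)^\perp \subset L_Y^\hF(c/R).
\end{equation}
For the same reason, for fixed $\eps$ and $R$,
\begin{equation} \label{eqn: volumes}
\vol L_Y^\hF(\eps) \asymp \Delta_H(Y)^{-1}, \qquad \vol B_Y^\hF(R) \asymp \Delta_H(Y).
\end{equation}

The exponential map is injective and equivariant on a $G$-domain containing $0$. The terms of degree $n$ in the Campbell--Hausdorff series have coefficients of size at most $|p|^{1 - n}$. It therefore follows from \eqref{eqn: norms} that there is $\eps_0 \le |p|^2$, independent of $Y$, such that the following hold for $\eps \le \eps_0$:
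\begin{itemize}
\item $J_Y(\eps) = \exp L_Y(\eps)$ is a compact open subgroup of $G$;
\item $\chi_Y(e^X) = \psi(\langle Y, X\rangle)$ defines a character of $J_Y(\eps)$; and
\item for $\eps' \le \eps$, the map $\exp$ carries the cosets of $L_Y(\eps')$ in $L_Y(\eps)$ to the cosets of $J_Y(\eps')$, and carries Haar measure to Haar measure.
\end{itemize}
Whenever we speak of $(Y, \eps)$, we assume that $\eps \le \eps_0$. Following \cite{Kim04}, we call $Y + L_Y(\eps)^\perp$ the dual blob of $(Y, \eps)$.

\subsection{Dual blobs and associativity}

For $r \ge 1$ and $Z, Z' \in \gF$, write $Z \approx_r Z'$ if every closed disc of radius $r$ in $\bar F$ contains equally many eigenvalues of $Z$ and of $Z'$, counted with multiplicity. This is an equivalence relation.

Extend $\Delta$ to $\gF$ by $\Delta(Z) = \prod_\lambda \max(1, |\lambda|)^{1/2}$, the product being over the eigenvalues of $Z$. Then $Z \approx_r Z'$ implies $\Delta(Z) \le r^{d/2}\Delta(Z')$. Also, the set $\{Y \in \tF : Y \approx_r Z\}$ is covered by a number of unit balls that is bounded independently of $Z$. Indeed, each $\alpha(Y)$ must lie within $r$ of one of the $d$ eigenvalues of $Z$.

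\begin{lm} \label{lm: eigenvalues}
If $R \ge 1$ and $Z \in Y + B_Y(R)$, then $Z \approx_r Y$ for all $r > R^2$.
\end{lm}

\begin{proof}
Write $Z = Y + (b_{ij})$. Suppose that $z \in \bar F$ satisfies $|z - y_i| > R^2$ for all $i$. Then
\[ |b_{ij}| \le R\max(|z - y_i|, |z - y_j|)^{1/2} < |z - y_i|^{1/2}|z - y_j|^{1/2}. \]
Expanding the determinant, we get $|\det(z - Z)| = \prod_i |z - y_i|$.

Let $a \in \bar F$, and let $r > R^2$ lie in $|\bar F^\times|$. The residue field of $\bar F$ is infinite, so we can choose $z$ with $|z - \lambda| = \max(r, |a - \lambda|)$ for every eigenvalue $\lambda$ of $Y$ or $Z$. Thus $\prod_\lambda \max(r, |a - \lambda|)$ is the same for $Y$ and for $Z$. By continuity, this holds for all $r > R^2$. The right derivative of its logarithm with respect to $\log r$ is the number of eigenvalues with $|a - \lambda| \le r$.
\end{proof}

Recall that any two irreducible representations of compact open subgroups that occur in one irreducible representation of $G$ intertwine. Suppose that $g$ intertwines $(Y, \eps)$ and $(Y', \eps')$. Then $Y - \Ad(g)Y'$ lies in the dual of $L_Y(\eps) \cap \Ad(g)L_{Y'}(\eps')$. Equivalently, the first dual blob meets the $g$-conjugate of the second. Together with \eqref{eqn: duals} and Lemma \ref{lm: eigenvalues}, this proves the following.

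\begin{lm} \label{lm: associate}
Given $\tF, \tF', \eps, \eps'$, there is $r$ with the following property. If an irreducible representation of $G$ contains $(Y, \eps)$ and $(Y', \eps')$, with $Y \in \tF$ and $Y' \in \tF'$, then $Y \approx_r Y'$.
\end{lm}

\section{A partition of $\hF$, and the shape of $f_\pi$ near a semisimple element}

\subsection{Packets and cells}

Let $\H$ be a full-rank subgroup.

\begin{df}
Let $Y \in \tF \subset \hF$ and $C \ge 1$. A \emph{$C$-packet at $Y$} is a function on $\hF$ that is supported in $Y + B_Y^\hF(C)$ and invariant under translation by $B_Y^\hF(1/C)$.
\end{df}

\begin{prop} \label{prop: cells}
Let $\Lambda \subset \hF$ be a lattice. There are a constant $C$, a finite set $\mcT$ of Cartan subalgebras of $\hF$, a partition of $\hF$ into $H$-domains $\Omega_i$, and elements $Y_i \in \tF_i \in \mcT$, with the following properties.
\begin{enumerate}[label=(\alph*)]
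\item\label{cells: sparse} Every unit ball in a member $\tF$ of $\mcT$ contains $Y_i$ for at most $C$ indices $i$ with $\tF_i = \tF$.
\item\label{cells: packet} For every $\Lambda$-invariant $\phi \in C_c^\infty(\hF)$ and every $i$, there is a $C$-packet $\phi_i$ at $Y_i$ such that
\[ \phi_i \sim \one_{\Omega_i}\phi, \qquad \sup|\phi_i| \le C\|\one_{\Omega_i}\phi\|. \]
\end{enumerate}
\end{prop}

We call $\Omega_i$ a cell, and $Y_i$ its center. The point is that $C$ does not depend on the cell.

Write $\hF = \zF \oplus \hF'$, with $\zF$ the center and $\hF'$ the derived algebra. Let $A$ be a maximal split torus of $H$, and $K$ a special maximal compact subgroup attached to a vertex in the apartment of $A$. To prove the proposition, we may shrink $\Lambda$. We therefore assume that $\Lambda = \Lambda_\zF \oplus \Lambda'$, where $\Lambda' \subset \hF'$ is a Moy--Prasad lattice at this vertex. Then $\Lambda$ is $K$-stable, and is the sum of its intersections with the weight spaces of $A$.

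Let $N$ be the seminorm on $\hF$ whose unit ball is $\zF + \Lambda$. Let $\rho(X)$ be the largest absolute value of an eigenvalue of $\ad X$ on $\hF$. The sets $\{\rho \le r\}$, for $r > 0$, are $H$-domains.

\subsection{Moving a function towards the semisimple elements}

The next lemma is the contraction argument of Howe and Harish-Chandra \cite{How74, HC99}. We include the proof because we need it uniformly in $r$.

\begin{lm} \label{lm: Howe}
There is $C_1$ with the following property. For every $r \ge 1$ and every $\Lambda$-invariant $\phi \in C_c^\infty(\hF)$, there is a $\Lambda$-invariant $\phi' \in C_c^\infty(\hF)$, supported in $\{N \le C_1r\}$, such that $\one_{\{\rho \le r\}}\phi \sim \one_{\{\rho \le r\}}\phi'$.
\end{lm}

\begin{proof}
Let $e \in \hF'$ be nilpotent, with $N(e) = 1$. The nilradical $\uF$ of its Jacobson--Morozov parabolic satisfies $e \in \uF \subset [\hF, e]$. By the Iwasawa decomposition, $\uF$ is the sum of the positive weight spaces of a cocharacter $\nu$ of a $K$-conjugate of $A$. Put $a = \nu(\varpi)$. Since $\Lambda$ is graded by $\nu$, we have
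\[ N(\Ad(a)e) < 1, \qquad \Lambda_e := \Lambda + \Ad(a)^{-1}\Lambda \subset \Lambda + \uF. \]
Choose $v_1, \dots, v_n \in \hF'$ such that the elements $[v_k, e]$ represent $\Lambda_e/\Lambda$.

Let $X \in \zF + tX_1$, where $X_1 \in \hF'$ is close enough to $e$, and $t \in F$ is large enough in terms of $e$. Then $\exp(t^{-1}v_k)$ carries $X + \Lambda$ to $X + [v_k, e] + \Lambda$. Hence
\[ \one_{X + \Lambda} \sim n^{-1}\one_{X + \Lambda_e} \sim n^{-1}\one_{\Ad(a)(X + \Lambda_e)}. \]
The last function is $\Lambda$-invariant, and $N < N(X)$ on its support.

By compactness, there is $C_1 \ge 1$ such that this applies, for one of finitely many $e$, whenever $N(X_1) = 1$, $\rho(X_1) \le 1/C_1$ and $|t| > C_1$.

Now consider a coset of $\Lambda$ on which $N > C_1r$. If it does not meet $\{\rho \le r\}$, we may discard it. Otherwise it contains an element $X$ to which the above applies. We conclude by induction on the value of $N$.
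\end{proof}

\subsection{Construction of the cells}

\begin{proof}[Proof of Proposition \ref{prop: cells}]
We use induction on $\dim \hF$. We treat separately the regions $\varpi^{-j}\Sigma$, for $j > j_0$, and the region $\{\rho \le q^{j_0}\}$, where $\Sigma = \{q^{-1} < \rho \le 1\}$. The integer $j_0$ will be increased finitely many times. If $\hF$ is abelian, only the last region occurs.

\emph{Step 1: slices.} Let $s \in \Sigma \cap \hF'$ be semisimple. Its centralizer $\H_s$ is a full-rank subgroup of smaller dimension, and $\hF = \hF_s \oplus \qF$, where $\qF = [\hF, s]$. Let $\omega$ be the set of $X \in \hF_s$ such that $\rho(X - s)$ is less than all distances between distinct eigenvalues of $\ad s$ on $\hF$.

The set $\omega$ is an $H_s$-domain, contained in $\Sigma$ and stable under translation by $\zF$. The eigenvalues of $X \in \omega$ on $\qF$ have the same absolute values as those of $s$. We can recover $\ad s$ from $X \in \omega$, continuously and equivariantly, by grouping the eigenvalues of $\ad X$ into clusters. Since the orbit of $s$ is closed, we obtain the following standard facts (cf.\ \cite[Section 2]{HC99}):
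\begin{itemize}
\item if $\Ad(h)\omega$ meets $\omega$, then $h \in H_s$;
\item ${}^H\omega$ is an $H$-domain; and
\item the set of $h$ such that $\Ad(h)\omega$ meets $\{N \le C_1\}$ is compact modulo $H_s$.
\end{itemize}

The semisimple elements of $\Sigma$ are conjugate, modulo $\zF$, into a compact set of semisimple elements. So finitely many of the sets ${}^H\omega$ cover $\Sigma$. After removing from each $\omega$ the conjugates of the preceding ones, we may assume that they partition $\Sigma$. Fix one of them.

\emph{Step 2: descent.} Choose $\beta \in C_c^\infty(H)$ such that $\int_{H_s}\beta(hm)\,dm = 1$ whenever $\Ad(h)\omega$ meets $\{N \le C_1\}$. Choose a lattice $\Lambda_s \subset \hF_s$ such that $\Ad(h)\Lambda_s \subset \Lambda$ for all $h$ in the support of $\beta$.

Put $\omega_j = \varpi^{-j}\omega$ and $d_j = |\det(\ad \varpi^{-j}s \mid \qF)|^{1/2} \asymp q^{j\dim\qF/2}$. Given $\phi$, let $\phi'$ be as in Lemma \ref{lm: Howe} with $r = q^j$. Define a function on $\hF_s$ by
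\[ \phi_s(X) = d_j\one_{\omega_j}(X)\int_H \beta(h)\phi'(\Ad(h)X)\,dh. \]
Then
\begin{equation} \label{eqn: descent}
I_Z^{H_s}(\phi_s) = I_Z^H(\phi) \quad \text{for regular semisimple $Z \in \omega_j$.}
\end{equation}
The integral defining $\phi_s$ is supported in $\zF + \varpi^{-j}Q$, for a fixed compact set $Q$, and $\one_\omega$ is uniformly locally constant on $\zF + Q$. Hence $\phi_s$ is $\Lambda_s$-invariant for $j > j_0$.

Apply the inductive hypothesis to $(\H_s, \Lambda_s)$. This gives a constant $C'$, a finite set of Cartan subalgebras, and cells with centers, none of which depend on $j$. For each such cell $\Omega'$ that meets $\omega_j$, we declare $\Omega = {}^H(\Omega' \cap \omega_j)$ to be a cell of $\hF$, with the same center $Y$ as $\Omega'$. These cells partition ${}^H\omega_j$.

\emph{Step 3: the position of $Y$.} Put $B = Y + B_Y^{\hF_s}(C')$. We claim that $B \subset \omega_j$ for $j > j_0$. Translating by $\zF$, we may assume in this step and the next that $Y \in \hF'$.

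Choose a regular semisimple $Z \in \Omega' \cap \omega_j$, and take $\phi = \one_{Z + \Lambda}$. By \eqref{eqn: descent}, the packet attached to $\phi_s$ and $\Omega'$ has a non-zero orbital integral at $Z$. So $B$ meets $\omega_j$. An element of $B \cap \omega_j$ has bounded $\zF$-component, and hence has eigenvalues of size $\ll q^j$. Lemma \ref{lm: eigenvalues} gives $|Y| \ll q^j$.

Thus $\varpi^jB$ lies in a fixed compact set, has diameter $\ll q^{-j/2}$, and meets $\omega$. Since $\omega$ is open and closed, the claim follows. In particular $Y \in \omega_j$, so $|\alpha(Y)| \asymp q^j$ for the roots $\alpha$ in $\qF$.

\emph{Step 4: lifting a packet.} For a small constant $\delta > 0$, put
\[ \mcV = \{v \in \qF : |v| \le \delta q^{-j/2}\}, \qquad \mcQ = [\mcV, Y]. \]
The lattice $\mcQ \subset \qF$ lies between two balls of radius $\asymp \delta q^{j/2}$. For $v \in \mcV$ and $Z \in B$, we have $\Ad(e^v)Z = Z + [v, Y] + E(v, Z)$, where
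\[ E(v, Z) = [v, Z - Y] + \sum_{n \ge 2}\frac{(\ad v)^nZ}{n!}. \]
Here $|Z - Y| \ll q^{j/2}$ and $|Z| \ll q^j$. Hence $|E(v, Z)| \ll \delta$. Likewise $|E(v, Z) - E(v', Z')| \ll \delta|t|$ if $v - v' \in t\mcV$ and $Z - Z' \in tB_Y^{\hF_s}(C')$, with $t \in \mO$. The implied constants do not depend on $\delta$ or $j$.

Choose $\delta$ small, and then $j_0$ large. Then $E$ takes values in $\varpi(B_Y^{\hF_s}(1/C') + \mcQ)$, and Remark \ref{rmk: Hensel} applies. So $(v, Z) \mapsto \Ad(e^v)Z$ is a bijection from $\mcV \times B$ to $B + \mcQ$, and the $\hF_s$-component of $\Ad(e^v)Z$ lies in $Z + B_Y^{\hF_s}(1/C')$.

Let $\phi^\flat$ be the $C'$-packet attached to $\phi_s$ and $\Omega'$. For $Z \in \hF_s$ and $X \in \qF$, put
\[
\phi^\sharp(Z + X) = \kappa\,\phi^\flat(Z)\one_\mcQ(X), \qquad \kappa^{-1} = d_j\vol(e^\mcV H_s/H_s) \asymp 1.
\]
Since $w_\alpha(Y) \asymp q^{j/2}$ for the roots in $\qF$, this is a $C$-packet at $Y$, with $C$ independent of $j$ and $\Omega'$.

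By the preceding paragraph, $\phi^\sharp$ is supported in $\Ad(e^\mcV)B \subset {}^H\omega_j$, and $\phi^\sharp(\Ad(e^v)Z) = \kappa\phi^\flat(Z)$ for $(v, Z) \in \mcV \times B$. The first fact in Step 1 now gives $I_Z^H(\phi^\sharp) = I_Z^{H_s}(\phi^\flat)$ for regular semisimple $Z \in \omega_j$. By \eqref{eqn: descent}, $\phi^\sharp \sim \one_\Omega\phi$. Finally, the $H$-classes in $\Omega$ correspond bijectively to the $H_s$-classes in $\Omega' \cap \omega_j$, so
\[ \sup|\phi^\sharp| \ll \sup|\phi^\flat| \ll \|\one_{\Omega'}\phi_s\| \asymp \|\one_\Omega\phi\|. \]

\emph{Step 5: the remaining region.} Now fix $j_0 \ge 1$, and add one Cartan subalgebra to $\mcT$. Let $z$ run over representatives for $\zF/\Lambda_\zF$. Let $\Omega_z$ be the set of $X \in z + \Lambda_\zF + \hF'$ with $\rho(X) \le q^{j_0}$, and give it the center $z$.

By Lemma \ref{lm: Howe}, $\one_{\Omega_z}\phi$ is equivalent to the translate by $z$ of an element of a fixed finite-dimensional subspace $\mathcal W \subset C_c^\infty(\hF)$. For large $C$, all elements of $\mathcal W$ are $C$-packets at $0$. The seminorm $\|\cdot\|$ is invariant under translation by $\zF$, and is a norm on $\mathcal W/{\sim}$. Choosing a linear section of $\mathcal W \to \mathcal W/{\sim}$, we obtain \ref{cells: packet} for these cells.

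It remains to check \ref{cells: sparse}. A unit ball in a Cartan subalgebra meets $\varpi^{-j}\Sigma$ for at most one $j > j_0$. There are finitely many $\omega$, and for each of them \ref{cells: sparse} holds by induction. The centers $z$ satisfy \ref{cells: sparse} as well.
\end{proof}

We will use the proposition after rescaling and taking Fourier transforms.

\begin{df}
An \emph{$(\eps_1, \eps_2)$-test function at $Y$} is a function $f$ on $\hF$ that is supported in $L_Y^\hF(\eps_1)$ and satisfies $f(X + u) = \psi(-\langle Y, u\rangle)f(X)$ for all $u \in L_Y^\hF(\eps_2)$.
\end{df}

\begin{cor} \label{cor: cells}
There is a finite set $\mcT$ of Cartan subalgebras of $\hF$ with the following property. For every $\eps_1 > 0$, there are $\eps_2 \in (0, \eps_1]$, a lattice $L \subset \hF$, a constant $C$, a partition of $\hF$ into $H$-domains $\Omega_i$, and elements $Y_i \in \tF_i \in \mcT$ satisfying Proposition \ref{prop: cells}\ref{cells: sparse}, such that the following holds. For every $f \in C_c^\infty(L)$ and every $i$, there is an $(\eps_1, \eps_2)$-test function $f_i$ at $Y_i$ with
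\[ \hat f_i \sim \one_{\Omega_i}\hat f, \qquad \sup|f_i| \le C\Delta_H(Y_i)\|\hat f_i\|. \]
\end{cor}

\begin{proof}
Apply Proposition \ref{prop: cells} to any lattice $\Lambda$, and call its constant $C_0$. By \eqref{eqn: norms}--\eqref{eqn: volumes}, the inverse Fourier transform of a $C_0$-packet $\phi$ at $Y$ is a $(cC_0, 1/C_0)$-test function at $Y$, of size $\ll \Delta_H(Y)\sup|\phi|$.

Let $0 \ne \lambda \in \mO$. Put $L = \lambda\Lambda^\perp$, and multiply all cells and centers by $\lambda^{-1}$. For $Y' = \lambda^{-1}Y$, we have $w_\alpha(Y) \le w_\alpha(Y') \le |\lambda|^{-1/2}w_\alpha(Y)$. Hence
\[
\lambda L_Y^\hF(cC_0) \subset L_{Y'}^\hF(|\lambda|^{1/2}cC_0), \qquad
\lambda L_Y^\hF(1/C_0) \supset L_{Y'}^\hF(|\lambda|/C_0).
\]
It suffices to fix $\lambda$ small enough, and to apply the proposition to the $\Lambda$-invariant function $Z \mapsto \hat f(\lambda^{-1}Z)$.
\end{proof}

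\subsection{Test functions detect $K$-types}

For the rest of this section, $\gamma \in G$ is elliptic and $\H$ is its connected centralizer. We use $U$, $\theta_\pi$ and $f_\pi^\gamma$ as in Subsection \ref{subsec: pseudo}. The next lemma plays the role of the compatibility of $K$-types with descent in \cite{KSV20} and \cite[Lemma 4.4.4]{Spi18}.

\begin{lm} \label{lm: detect}
Let $\tF$ be a Cartan subalgebra of $\hF$. For all sufficiently small $\eps_1$ and all $\eps_2 \le \eps_1$, there is $\eps > 0$ with the following property. If $f$ is an $(\eps_1, \eps_2)$-test function at $Y \in \tF$ and $\theta_\pi(f) \ne 0$, then $\pi$ contains $(Y, \eps)$.
\end{lm}

\begin{proof}
Write $\gF = \hF \oplus \qF$, where now $\qF = (\Ad\gamma - 1)\gF$. The matrix $\Ad\gamma$ is diagonal, with entries of absolute value $1$, so it preserves $|\cdot|_Y$. There is $c_\gamma \in (0, 1]$ such that $|(\Ad\gamma^{-1} - 1)v|_Y \ge c_\gamma|v|_Y$ for all $Y$ and all $v \in \qF$. Put $\eps = c_\gamma\eps_2$. Then
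\[ \mcM := L_Y^\hF(\eps_2) + (\Ad\gamma^{-1} - 1)L_Y^\qF(\eps_2) \supset L_Y(\eps). \]
We take $\eps_1 \le \eps_0$ so small that $L_0^\hF(\eps_1) \subset U$ and $|p|^{-1}\eps_1 \le c_\gamma|\varpi|$.

We may assume that $f$ is the restriction of $\psi(-\langle Y, \cdot\rangle)$ to a coset $X + L_Y^\hF(\eps_2)$, with $X \in L_Y^\hF(\eps_1)$. For $u \in L_Y^\hF(\eps_2)$ and $v \in L_Y^\qF(\eps_2)$, put $v' = \Ad(\gamma^{-1})v$, and define $\Xi(u, v)$ by
\[ \exp\Xi(u, v) = e^{v'}e^{X + u}e^{-v}. \]
Then $\Xi(u, v) = X + u + v' - v + E(u, v)$, where $E$ is a sum of iterated commutators, each involving $v$ or $v'$. By \eqref{eqn: norms}, $|E|_Y \le |p|^{-1}\eps_1\eps_2$, and $E$ has Lipschitz constant at most $|p|^{-1}\eps_1$ for $|\cdot|_Y$. By Remark \ref{rmk: Hensel}, $\Xi$ is a bijection onto $X + \mcM$ that preserves normalized Haar measure.

The element $\gamma\exp\Xi(u, v)$ is the conjugate of $\gamma e^{X + u}$ by $e^v$. Since $\chi_Y$ is a character of $J_Y(\eps_1)$ and $Y$ is orthogonal to $\qF$, we have $\psi(\langle Y, \Xi(u, v)\rangle) = \psi(\langle Y, X + u\rangle)$. Therefore $\theta_\pi(f)$ is a positive multiple of
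\[ \int_{X + \mcM}\Theta_\pi(\gamma e^Z)\chi_Y(e^Z)^{-1}\,dZ. \]
Break $X + \mcM$ into cosets of $L_Y(\eps)$. The integral becomes a linear combination of traces $\tr(\pi(g)P)$, where $g \in G$ and $P$ is the projection onto the $\chi_Y$-eigenspace of $J_Y(\eps)$. Hence $P \ne 0$.
\end{proof}

\subsection{The descent of $f_\pi$ is a bounded sum of test functions}

\begin{prop} \label{prop: expansion}
There are $\eps, \eps_1, C > 0$, an $H$-domain $U_1 \subset U$ containing $0$, a finite set $\mcT$ of Cartan subalgebras of $\hF$, and elements $Y_i \in \tF_i \in \mcT$ satisfying Proposition \ref{prop: cells}\ref{cells: sparse}, such that the following holds for every $\pi \in \Pi_2(G)$. The set
\[ S(\pi) = \{i : \text{$\pi$ contains $(Y_i, \eps)$}\} \]
has at most $C$ elements, and there is $\varphi \in C_c^\infty(\hF)$ such that
\[
|\varphi| \le C\sum_{i \in S(\pi)}\Delta_H(Y_i)\one_{L_{Y_i}^\hF(\eps_1)}
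\quad\text{and}\quad O_{\gamma e^X}(f_\pi) = O_X(\varphi)
\]
for all semisimple $X \in U_1$.
\end{prop}

\begin{proof}
Take $\mcT$ from Corollary \ref{cor: cells}. Choose $\eps_1$ small enough for Lemma \ref{lm: detect} to apply to every member of $\mcT$. The corollary then provides $\eps_2$, $L$, $\Omega_i$ and $Y_i$, and the lemma provides $\eps$. The bound on $|S(\pi)|$ follows from Lemma \ref{lm: associate}, the covering statement before Lemma \ref{lm: eigenvalues}, and Proposition \ref{prop: cells}\ref{cells: sparse}.

We work in the inner product space of cuspidal functions modulo $\sim$. If $f \in C_c^\infty(L)$ is cuspidal, then so is each $f_i$, by Remark \ref{rmk: review}\ref{isometry}. The class of $f_i$ depends linearly on $f$, and $f \sim \sum_i f_i$, where only finitely many terms are non-zero.

Let $V_i$ be the space of classes of the $f_i$, as $f$ runs over the cuspidal elements of $C_c^\infty(L)$. It is finite dimensional, because the space of $(\eps_1, \eps_2)$-test functions at $Y_i$ is. The $V_i$ are mutually orthogonal, because the cells are disjoint and the Fourier transform is an isometry. By \eqref{eqn: pairing} and Lemma \ref{lm: detect}, $f_\pi^\gamma$ is orthogonal to $V_i$ for all $i \notin S(\pi)$.

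For $i \in S(\pi)$, let $\varphi_i$ be the orthogonal projection of $f_\pi^\gamma$ to $V_i$. Then $\|\varphi_i\| \le \|f_\pi^\gamma\| \ll 1$. By Corollary \ref{cor: cells}, we may represent $\varphi_i$ by a function supported in $L_{Y_i}^\hF(\eps_1)$, of size $\ll \Delta_H(Y_i)$. Put $\varphi = \sum_{i \in S(\pi)}\varphi_i$.

The cuspidal function $f_\pi^\gamma - \varphi$ is orthogonal to every $V_i$, hence to every cuspidal $f \in C_c^\infty(L)$. Taking $f$ supported near a regular elliptic element of $L$, we see that all regular semisimple orbital integrals of $f_\pi^\gamma - \varphi$ vanish on ${}^HL$. By Remark \ref{rmk: review}\ref{domain}, we can choose an $H$-domain $U_1$ with $0 \in U_1 \subset U \cap {}^HL$. Remark \ref{rmk: review}\ref{density} finishes the proof.
\end{proof}

\section{The proof of Theorem \ref{thm: main}\ref{thm: degree} --- the size of the formal degree}

\subsection{Every $K$-type in $\pi$ is large}

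Fix a lattice $L \subset \gF$, so small that $K = \exp L$ is a pro-$p$ subgroup of every $G_\mcF$, and that R.~Howe's Kirillov theory applies to it (\cite{How77}; see also \cite[Theorem 17.1]{HC99}). We use that theory in the following form, which is valid for all $p$.

Let $\tau$ be an irreducible representation of $K$, and let $\tau_1, \dots, \tau_n$ be its distinct conjugates under the group $K^{1/2} = \exp(\frac12L)$. Then there is a $K^{1/2}$-orbit $\mcO \subset \gF/L^\perp$ such that
\begin{equation} \label{eqn: Kirillov}
\dim(\tau)\sum_{k = 1}^n \tr\tau_k(e^X) = \sum_{Z \in \mcO}\psi(\langle Z, X\rangle) \qquad (X \in L).
\end{equation}
Since $n \le [K^{1/2} : K]$, it follows that $\dim(\tau)^2 \asymp |\mcO|$.

\begin{lm} \label{lm: large}
Fix $\tF$ and $\eps$. Suppose that an irreducible representation of $G$ contains $(Y, \eps)$, with $Y \in \tF$, and also contains an irreducible representation $\tau$ of $K$. Then $\dim(\tau) \gg \Delta(Y)$.
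\end{lm}

\begin{proof}
For some $g \in G$, the $g$-conjugate of $\chi_Y$ occurs in the restriction of $\tau$ to the group $\exp(L \cap \Ad(g)L_Y(\eps))$. Integrate \eqref{eqn: Kirillov} against the inverse of this character. The result is positive, so some coset in $\mcO$ contains an element $Z$ of $\Ad(g)(Y + L_Y(\eps)^\perp)$. By Lemma \ref{lm: eigenvalues}, $\Delta(Z) \asymp \Delta(Y)$.

For $v \in L$, the operator $(e^{\ad v} - 1)/\ad v$ is an automorphism of $L^\perp$. So $e^v$ fixes $Z + L^\perp$ if and only if $[v, Z] \in L^\perp$. Fix $m \ge 0$ with $\varpi^mL^\perp \subset L$, and put $T = \ad(\varpi^mZ)$. Then
\[ |\mcO| \ge [L : L \cap T^{-1}L] = \max_{0 \le k \le d}\bigl\|{\textstyle\bigwedge^k}T\bigr\|. \]
Here the norms are operator norms for the lattices $\bigwedge^kL$, and the equality follows from the theory of elementary divisors. The norm of $\bigwedge^kT$ is at least the absolute value of any product of $k$ eigenvalues of $T$. Hence $|\mcO| \ge \Delta(\varpi^mZ)^2 \gg \Delta(Y)^2$.
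\end{proof}

\subsection{Upper and lower bounds}

\begin{prop} \label{prop: degree}
Fix $\tF$ and $\eps$. If $\pi \in \Pi_2(G)$ contains $(Y, \eps)$, with $Y \in \tF$, then $\deg(\pi) \asymp \Delta(Y)$. The number of $\pi \in \Pi_2(G)$ that contain $(Y, \eps)$ is bounded independently of $Y$.
\end{prop}

\begin{proof}
Apply the Plancherel formula to the idempotent attached to $(J_Y(\eps), \chi_Y)$, and discard the continuous spectrum. By \eqref{eqn: volumes},
\begin{equation} \label{eqn: Plancherel}
\sum_{\pi \text{ contains } (Y, \eps)}\deg(\pi) \le \vol(J_Y(\eps))^{-1} \ll \Delta(Y).
\end{equation}
This gives the upper bound for $\deg(\pi)$.

The irreducible representations of the pro-$p$ group $K$ have $p$-power dimension. Let $p^a$ be the least dimension of one that occurs in $\pi$. Then $p^a$ divides the dimension of every finite-dimensional $K$-stable subspace of $\pi$, and in particular that of each $\pi_\mcF$.

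Put $M = \prod_\mcF [G_\mcF : K]$. By \eqref{eqn: EP}, the number $M\vol(K)\deg(\pi)$ is an integer divisible by $p^a$. It is positive, so it is at least $p^a$. By Lemma \ref{lm: large}, $p^a \gg \Delta(Y)$. This gives the lower bound. The last assertion follows from the lower bound and \eqref{eqn: Plancherel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}\ref{thm: degree}]
Apply Proposition \ref{prop: expansion} with $\gamma = 1$ and $X = 0$. Since $f_\pi(1) = \deg(\pi) \ne 0$, the set $S(\pi)$ is not empty. We may therefore take $\Gamma_\pi = Y_i$, for any $i \in S(\pi)$. The estimate is Proposition \ref{prop: degree}.
\end{proof}

In particular, since $\Delta \ge 1$, we have $\deg(\pi) \gg 1$.

\section{The proof of Theorem \ref{thm: main}\ref{thm: fixed} and \ref{thm: uniform} --- the orbital integrals of $f_\pi$ are small}

\subsection{The bound at a fixed element}

\begin{lm} \label{lm: exponent}
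Let $\gamma \in G$ be semisimple, with connected centralizer $\H$, and let $\tF$ be a Cartan subalgebra of $\hF$. Then $\Delta_H(Y) \ll \Delta(Y)^{\eta(\gamma)}$ for $Y \in \tF$. If $\gamma$ is non-central in every absolutely simple factor of $\G$, then $\eta(\gamma) \le 1 - 1/|\Phi|$.
\end{lm}

\begin{proof}
For $t \ge 0$, let $\Psi_t = \{\alpha \in \Phi : |\alpha(Y)| \le q^t\}$, and let $\Psi'_t$ be the set of roots in its span. There is $c$, independent of $Y$ and $t$, such that $\Psi'_t \subset \Psi_{t + c}$. Hence
\[
|\Phi_\gamma \smallsetminus \Psi_{t + c}| \le |\Phi_\gamma \smallsetminus \Psi'_t| \le \eta(\gamma)|\Phi \smallsetminus \Psi'_t| \le \eta(\gamma)|\Phi \smallsetminus \Psi_t|.
\]
Integrating over $t \ge 0$ gives $2\log_q\Delta_H(Y) \le c|\Phi| + 2\eta(\gamma)\log_q\Delta(Y)$.

Now suppose that $\Phi \smallsetminus \Psi \subset \Phi_\gamma$ for one of the subsets $\Psi$ in the definition of $\eta(\gamma)$. The root spaces for $\Phi \smallsetminus \Psi$ are normalized, as a sum, by the Levi subalgebra attached to $\Psi$, so they generate a non-zero ideal of $\gF \otimes \bar F$. The element $\gamma$ acts trivially on this ideal, and is therefore central in some simple factor. This proves the second assertion.
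\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}\ref{thm: fixed}]
By Subsection \ref{subsec: pseudo}, we may assume that $\gamma$ is elliptic. Use the notation of Proposition \ref{prop: expansion}. Lemma \ref{lm: exponent} and Proposition \ref{prop: degree} give
\begin{equation} \label{eqn: DeltaH}
\Delta_H(Y_i) \ll \Delta(Y_i)^{\eta(\gamma)} \ll \deg(\pi)^{\eta(\gamma)} \qquad (i \in S(\pi)).
\end{equation}
Since $O_\gamma(f_\pi) = \varphi(0)$ and $|S(\pi)| \ll 1$, the result follows.
\end{proof}

\subsection{Orbital integrals of thin sets}

From now until the end of this section, $\G$ is almost simple over $F$.

\begin{lm} \label{lm: thin}
Let $L \subset \gF$ be a lattice, and $\ell \colon \gF \to \bar F$ a non-zero $F$-linear map. For $\delta > 0$, put $L_\delta = \{X \in L : |\ell(X)| \le \delta\}$. Then
\[ I_s(\one_{L_\delta}) \ll \delta^{1/(2d)}, \]
uniformly in $\delta$ and in the non-zero semisimple element $s \in \gF$.
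\end{lm}

\begin{proof}
Let $N$ be the norm with unit ball $L$, and let $K$ be a compact open subgroup that preserves it. We first show that
\begin{equation} \label{eqn: sublevel}
\vol\{k \in K : |\ell(\Ad(k)X)| \le \delta\} \ll (\delta/N(X))^{1/(2d)} \qquad (X \ne 0).
\end{equation}
We may assume that $N(X) = 1$. Consider only those $v \in \gF$ for which $\exp(\mO v) \subset K$ and $\ad v$ has operator norm at most $|p|^2$. Put
\[
g_{v, X}(t) = \ell(\Ad(e^{tv})X) = \sum_n a_nt^n/n!, \qquad a_n = \ell((\ad v)^nX).
\]
By the Cayley--Hamilton theorem, for each $n$ there is $m < d$ with $|a_n| \le |p|^{2(n - m)}|a_m|$. Since $|n!| \ge |p|^n$, a non-zero series $g_{v, X}$ has all its largest coefficients in degrees less than $2d$.

By Weierstrass preparation, $|g_{v, X}(t)| = b\prod_j|t - t_j|$ for $t \in \mO$. Here there are fewer than $2d$ factors, $|t_j| \le 1$, and $b$ is at least $b(v, X) := \sup_{t \in \mO}|g_{v, X}(t)|$. Hence
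\begin{equation} \label{eqn: one variable}
\vol\{t \in \mO : |g_{v, X}(t)| \le \delta\} \ll (\delta/b(v, X))^{1/(2d)}.
\end{equation}

The orbit of $X$ under an open subgroup spans a non-zero ideal, which must be $\gF$. So $b(v, X) > 0$ for some $v$. By compactness of the unit sphere, there are $c > 0$ and a finite set of elements $v$ such that every $X$ of norm $1$ satisfies $b(v, X) \ge c$ for one of them. For each such $v$, the set $\{k \in K : b(v, \Ad(k)X) \ge c\}$ is stable under left multiplication by $\exp(\mO v)$. These sets cover $K$. Applying \eqref{eqn: one variable} along the cosets of $\exp(\mO v)$ proves \eqref{eqn: sublevel}.

Since $s \ne 0$, we have $\dim(\gF/\gF_s) \ge 2$. Homogeneity and Remark \ref{rmk: review}\ref{Kottwitz} give
\[ I_s(\one_{\varpi^nL}) = q^{-n\dim(\gF/\gF_s)/2}I_{\varpi^{-n}s}(\one_L) \ll q^{-n} \qquad (n \ge 0). \]
Average $\one_{L_\delta}$ over $K$, and apply \eqref{eqn: sublevel} on each set $\{N = q^{-n}\}$. We get
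\[ I_s(\one_{L_\delta}) \ll \sum_{n \ge 0}(\delta q^n)^{1/(2d)}q^{-n} \ll \delta^{1/(2d)}. \qedhere \]
\end{proof}

\subsection{Uniformity in the element}

\begin{proof}[Proof of Theorem \ref{thm: main}\ref{thm: uniform}]
Only elliptic elements matter, and each of them is conjugate into one of finitely many compact maximal tori. These tori are covered by finitely many of the sets $\gamma\exp(U_1)$ of Proposition \ref{prop: expansion}. So we may fix an elliptic $\gamma$, and consider the non-central elements $\gamma e^X$ with $X \in U_1$ semisimple. For these,
\begin{equation} \label{eqn: local bound}
|D(\gamma e^X)|^{1/2}|O_{\gamma e^X}(f_\pi)| \ll \max_{i \in S(\pi)}\Delta_H(Y_i)\,I_X\bigl(\one_{L_{Y_i}^\hF(\eps_1)}\bigr).
\end{equation}
All the lattices $L_{Y_i}^\hF(\eps_1)$ lie in one fixed lattice $L \subset \hF$.

Suppose that $\gamma$ is not central. Since it is $F$-rational and the Galois group permutes the absolutely simple factors transitively, $\gamma$ is non-central in each of them. By Remark \ref{rmk: review}\ref{Kottwitz} and \eqref{eqn: DeltaH}, the right-hand side of \eqref{eqn: local bound} is $\ll \deg(\pi)^{\eta(\gamma)}$. By Lemma \ref{lm: exponent}, $\eta(\gamma) \le 1 - 1/(2d^2)$.

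Suppose that $\gamma$ is central. Then $\H = \G$ and $X \ne 0$. Let $Y = Y_i$, with $i \in S(\pi)$, and choose a root $\alpha$ for which $w_\alpha(Y)$ is largest. Then $w_\alpha(Y) \ge \Delta(Y)^{1/d}$. Let $\ell$ be the Killing pairing with a fixed root vector for $-\alpha$; only finitely many such $\ell$ occur. We have $L_Y(\eps_1) \subset L_\delta$, with $\delta \ll w_\alpha(Y)^{-1}$. By Lemma \ref{lm: thin} and Proposition \ref{prop: degree},
\[
\Delta(Y)\,I_X(\one_{L_Y(\eps_1)}) \ll \Delta(Y)^{1 - 1/(2d^2)} \ll \deg(\pi)^{1 - 1/(2d^2)}. \qedhere
\]
\end{proof}

\section{The proofs of Corollaries \ref{cor: count} and \ref{cor: global} --- counting representations}

\subsection{The growth of the discrete series}

\begin{proof}[Proof of Corollary \ref{cor: count}]
Let $r$ be the absolute rank, so that $|\Phi| = rh$.

For the upper bound, take the $Y_i$ from Proposition \ref{prop: expansion} with $\gamma = 1$. Every $\pi$ contains some $(Y_i, \eps)$, and there are boundedly many $Y_i$ in each unit ball. The function $\Delta$ is constant on unit balls in a Cartan subalgebra. By Proposition \ref{prop: degree}, it therefore suffices to show that
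\[ \vol\{Y \in \tF : \Delta(Y) \le x\} \ll x^{2/h} \]
for each Cartan subalgebra $\tF$.

Given $Y$, choose roots $\beta_1, \dots, \beta_r$ in turn, so that $|\beta_k(Y)|$ is least among the roots outside the span of $\beta_1, \dots, \beta_{k - 1}$. Put $t_0 = 0$ and $q^{t_k} = \max(1, |\beta_k(Y)|)$. The numbers $u_k = t_{k + 1} - t_k$, for $0 \le k < r$, are non-negative and lie in a fixed discrete subgroup of $\mathbb R$. Let $2n_k$ be the number of roots in the span of $\beta_1, \dots, \beta_k$. Then
\[ \log_q\Delta(Y) \ge \sum_{k = 0}^{r - 1}(n_r - n_k)u_k. \]
The set of $Y$ with given $(\beta_k)$ and $(u_k)$ has volume $\ll q^{\sum_k t_k} = q^{\sum_k (r - k)u_k}$.

The irreducible components of a proper Levi subsystem have Coxeter number less than $h$. So $n_k < kh/2$ for $0 < k < r$, while $n_r = rh/2$. Thus $b_k := (2/h)(n_r - n_k) - (r - k)$ is positive for $0 < k < r$. Summing first over $u_0$, we bound the total volume by a constant times
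\[ x^{2/h}\sum_{u_1, \dots, u_{r - 1}}q^{-\sum_{k > 0}b_ku_k} \ll x^{2/h}. \]

For the lower bound, let $\tF$ be elliptic, and let $\mathcal Y \subset \tF$ be a non-empty compact open set of regular elements. Fix $\eps$. For large $j$ and $Y \in \varpi^{-j}\mathcal Y$, the dual blob of $(Y, \eps)$ consists of regular elliptic elements, by \eqref{eqn: duals}. It is compact, so the elements of $G$ that intertwine $(Y, \eps)$ with itself lie in a compact set.

Any irreducible representation containing $(Y, \eps)$ therefore has a non-zero compactly supported matrix coefficient, and so is supercuspidal. Such a representation exists, and by Proposition \ref{prop: degree} its formal degree is $\asymp q^{jrh/2}$. The set $\varpi^{-j}\mathcal Y$ meets $\gg q^{jr}$ unit balls. By Lemma \ref{lm: associate}, each representation arises from boundedly many of them. We obtain $\gg q^{jr}$ representations of formal degree $\asymp q^{jrh/2}$, as required.
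\end{proof}

\subsection{Limit multiplicities}

\begin{proof}[Proof of Corollary \ref{cor: global}]
We follow \cite{KST20}. By the last property of $f_\sigma$ recalled in Subsection \ref{subsec: pseudo}, the left-hand side is the $L^2$-Lefschetz number of the Hecke operator $f_\sigma \otimes \phi$ with coefficients in $\xi$.

J.~Arthur's formula \cite[Theorem 6.1]{Art89} expresses this number as a sum over Levi subgroups $\mathcal M$ and semisimple classes $\gamma$ in $\mathcal M(k)$. Each term is a constant, independent of the Hecke operator, times the orbital integral at $\gamma$ of its constant term along $\mathcal M$. The sum may be taken over a finite set that depends only on a compact set containing the support of the operator. Since all the $f_\sigma$ are supported in $\bigcup G_\mcF$, this finite set can be chosen independently of $\sigma$.

For $\mathcal M \ne \mathcal G$, the regular semisimple orbital integrals of the constant term of $f_\sigma$ vanish, because those of $f_\sigma$ vanish at non-elliptic elements. Hence all its orbital integrals vanish \cite{Kaz86}, and only $\mathcal M = \mathcal G$ contributes.

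The term $\gamma = 1$ is $c\dim(\xi)\phi(1)f_\sigma(1)$, where $c$ is Arthur's non-zero constant $\chi(\mathcal G)$. Each of the finitely many other terms is a constant, depending on $\xi$ and $\phi$, times $O_\gamma(f_\sigma)$. Theorem \ref{thm: main}\ref{thm: fixed} bounds it by a multiple of $\deg(\sigma)^\eta$, and $\eta < 1$ by Lemma \ref{lm: exponent}.
\end{proof}

\end{document}
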